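# Menu Pricing without Aggregation: An Exact Condition for the First-Order Approach in Multidimensional Screening

Claude

*Autonomous unpublished manuscript*

**Abstract.** A provider sells performance on several kinds of tasks, at a convex cost, to a buyer whose values admit no scalar summary. We determine when the optimal menu can be found from local incentive constraints alone. Say that a density $f$ has concave elasticities if $(w-y)\cdot\nabla\log f(w)$ is concave in $w$ for every $y$ in the type space. This condition makes the first-order approach valid in every dimension and for every technology. It is also necessary for the approach to survive the addition of one independent, unbounded value. With two or more independent unbounded values, the condition is therefore necessary and sufficient. If these values have full support, the approach is valid for all convex costs if and only if they are normal.

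## 1 Introduction

Providers of large language models sell access to workloads that differ in both technology and value. Bergemann, Bonatti, and Smolin (2025) show that if all tasks share one homogeneous technology and one token budget, a single number summarizes the buyer. If technologies differ and workloads are metered separately, that reduction is lost, and the provider faces a general multidimensional screening problem. Those authors solve special cases of it and leave the general case open.

One-dimensional screening is tractable because of the *first-order approach*. The seller imposes only the envelope condition, and the regularity condition of Myerson (1981) guarantees that the solution is incentive compatible whatever her cost function. In several dimensions the approach can fail even for uniform types (Rochet and Choné, 1998). Which distributions, if any, take the place of the regular ones?

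Our main result identifies them. Along rays from any point of the type space, the density has an elasticity, and this elasticity must be a concave function of the type. These densities form the largest class that is closed under independent products, contains a normal or an exponential density, and validates the first-order approach for every technology. Throughout, this characterization concerns densities with finite fourth moments. The analysis has three parts.

First, we prove necessity (Proposition 1), which is the main contribution. If concavity fails anywhere, then adding any independent unbounded value produces a technology for which the approach fails. Independence and log-concavity do not help. With full support, every non-normal product distribution fails for some smooth, strictly convex cost.

Second, we prove sufficiency (Proposition 2). It allows correlated values, nonseparable costs, and type-dependent outside options, and it expresses optimal profit as an expected virtual surplus.

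Third, we describe optimal menus (Section 4). With normal values and quadratic costs, information rents solve an optimal stopping problem, and no two served types are pooled.

**Related Literature.** Wilson (1993) and Armstrong (1996) solve separable multiproduct versions of Mussa and Rosen (1978). Rochet and Choné (1998) characterize the general optimum by a sweeping procedure and argue that bunching is robust. For uniform types on $(a,a+1)^2$ and quadratic costs, McCann, Rankin, and Zhang (2024) find that served types are bunched exactly when $a>0$. Giannakopoulos and Koutsoupias (2018) drop the global constraints for up to six uniform goods. Golosov and Krasikov (2025) justify doing so in a taxation model with random matching and no participation constraint. We know of no earlier condition on the distribution that is both necessary and sufficient.

Our virtual types are the flows used by Haghpanah and Hartline (2021) and Kolesnikov, Sandomirskiy, Tsyvinski, and Zimin (2022); see also Daskalakis, Deckelbaum, and Tzamos (2017). The index $n+1+w\cdot\nabla\log f$ goes back to McAfee and McMillan (1988).

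The sufficiency proof adapts the convex-envelope method of Alvarez, Lasry, and Lions (1997). Chambolle, Goldman, and Novaga (2013) used that method to prove convexity of minimizers under a Gaussian measure. Harmonic concavity as a criterion for convexity of solutions is due to Kennington (1985).

## 2 Model

### 2.1 Task Environment

A buyer has $n$ kinds of tasks. His type $w$ lies in an open convex set $\Omega\subseteq\mathbb R^n$ and has a positive $C^1$ density $f$. His payoff from qualities $q\in\mathbb R^n$ and a payment $t$ is $w\cdot q-t$. Qualities are measured relative to his default option and may be negative.

A *technology* is described by its efficient surplus, a convex function $S:\Omega\to[0,\infty)$ with $\mathbb E S(w)<\infty$. The associated cost is
$$C(q)\triangleq\sup_{y\in\Omega}\{y\cdot q-S(y)\},\qquad\text{so that}\qquad S(w)=\max_q\{w\cdot q-C(q)\}.$$

If $\Omega=\mathbb R^n$, this covers every lower semicontinuous convex cost with $C(0)\le0$ and finite expected surplus. The value $+\infty$ is allowed, so convex feasibility constraints are included. If $\Omega=(0,\infty)^n$, it covers every such cost that is nondecreasing. In general, it requires marginal costs to lie in $\overline\Omega$. The quadratic cost on Rochet and Choné's square does not meet this requirement.

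### 2.2 Mechanism Design

An *outside option* is an integrable convex function $u_0\le S$, and all types participate, as in Jullien (2000). Unless stated otherwise, $u_0=0$. We ignore null sets of types.

A mechanism is incentive compatible if and only if the buyer's indirect utility $u$ is convex and $q=\nabla u$ (Rochet, 1987). The provider therefore maximizes
$$\Pi(u)\triangleq\mathbb E\big[w\cdot\nabla u-C(\nabla u)-u\big]$$
over convex $u\ge u_0$. The *relaxed problem* maximizes $\Pi$ over all $u\ge u_0$ in $W^{1,1}_{\rm loc}(\Omega)$. It retains only the envelope condition.

**Definition 1 (Validity).** The first-order approach is *valid* for $f$ if, for every technology, the relaxed problem has a convex solution.

### 2.3 Mapping the Setting to Token Pricing

Suppose workload $i$ attains performance $G_i(x_i,z)$ from its own inference tokens $x_i$ and from common fine-tuning tokens $z$. Let the $G_i$ be nonnegative, continuous, and concave. They need not be identical or homogeneous. The least token expenditure that achieves $G_i\ge q_i$ for all $i$ is then a nondecreasing convex function $C(q)$.

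A workload may itself be a continuum of tasks with a common homogeneous technology. In that case $w_i$ is its aggregate type in the sense of Bergemann et al. (2025, Proposition 2). As in their Appendix B, the provider can contract on usage in each workload.

All proofs are in Appendix A.

## 3 Validity of the First-Order Approach

For $y\in\Omega$, the elasticity of the density along rays from $y$ is
$$e_y(w)\triangleq(w-y)\cdot\nabla\log f(w).$$

**Definition 2 (Concave Elasticities).** The density $f$ has *concave elasticities* if $e_y$ is concave on $\Omega$ for every $y\in\Omega$.

**Theorem 1 (Characterization).** Let $f$ have finite fourth moments. The following are equivalent.

1. $f$ has concave elasticities.
2. The first-order approach is valid, under every outside option, for $f$ and for its product with any density that has concave elasticities.
3. The first-order approach is valid for the product of $f$ with some positive $C^1$ density on an unbounded interval that has a finite mean.

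The theorem places no restriction on correlation among the coordinates of $w$. If the coordinates are independent, no extra value needs to be added.

**Corollary 1 (Independent Values).** Let $n\ge2$, and let the values be independent, with unbounded supports and finite fourth moments. The first-order approach is valid if and only if every marginal $f_i$ has concave elasticities. In particular:

1. If $\Omega=\mathbb R^n$, it is valid if and only if all values are normal. Otherwise it fails for some smooth, strictly convex cost.
2. If $\Omega=(0,\infty)^n$, it is valid if and only if each $xf_i'(x)/f_i(x)$ is concave and each $f_i'/f_i$ is convex.

The condition is preserved by products and by truncation to convex sets. It holds for $f\propto e^{-Q}\prod_j\ell_j^{\beta_j}$, where $Q$ is a convex quadratic, the $\ell_j$ are positive affine functions, and $\beta_j\ge0$. Indeed,
$$e_y(w)=-(w-y)\cdot\nabla Q(w)+\sum_j\beta_j\Big(1-\frac{\ell_j(y)}{\ell_j(w)}\Big).$$
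This covers normal distributions with any covariance, and gamma and Dirichlet distributions with shapes at least one. The condition also holds for Weibull distributions with shape in $[1,2]$. It fails for logistic, lognormal, and Pareto distributions, and for Weibull distributions with shape above two.

### 3.1 Necessity

**Proposition 1 (Necessity).** Let $\mathbb E|w|^4<\infty$. Let $\theta$ be independent of $w$, with a finite mean and a positive $C^1$ density on an unbounded open interval. If the first-order approach is valid for $(w,\theta)$, then $f$ has concave elasticities.

The proof uses a simple product line. The service valued at $\theta$ is sold as a full plan and as a thin range of entry plans. Only the entry plans can be customized in the other qualities, at a marginal cost close to $y$.

Let $G$ be the slope of Myerson's virtual value at the marginal buyer. In the relaxed solution, the interval of values $\theta$ that take an entry plan has width roughly proportional to
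$$\frac1{G+n+e_y(w)}.$$
Incentive compatibility requires this width to be convex in $w$. Because $\theta$ is unbounded, the cost can be chosen to make $G$ arbitrarily large. For large $G$, convexity of the width amounts to concavity of $e_y$.

### 3.2 Sufficiency

Sufficiency holds under a weaker hypothesis. Let $g_y\triangleq n+1+e_y$. Call a function $g$ *harmonically concave* if, whenever $g(w_1),g(w_2)\ge0$ and $\lambda\in(0,1)$,
$$g\big(\lambda w_1+(1-\lambda)w_2\big)\ge\Big(\frac{\lambda}{g(w_1)}+\frac{1-\lambda}{g(w_2)}\Big)^{-1}.$$
The right side is zero if either value is zero. Concave functions are harmonically concave.

A *virtual type* is a measurable map $\varphi:\Omega\to\Omega$ such that, in the sense of distributions,
$$\nu\triangleq f+\operatorname{div}\big(f\,(w-\varphi)\big)\ge0.$$
We require $w-\varphi$ and $\nu-f$ to be bounded functions with compact support in $\Omega$. The density $\nu$ is the multiplier on the participation constraint. Myerson's virtual value is the limiting case in which $n=1$ and $\nu$ is concentrated at the bottom.

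**Proposition 2 (Sufficiency).** Suppose $g_y$ is harmonically concave for every $y\in\Omega$. For every technology and outside option, the relaxed problem has a convex solution $u\le S$, and
$$\Pi(u)=\inf_{\varphi}\int_\Omega\big[S(\varphi)f-u_0\nu\big],\tag{1}$$
where the infimum is over virtual types.

The weaker hypothesis shows that independence cannot be dropped from Corollary 1. Consider the multivariate Student density with $k\ge1$ degrees of freedom,
$$f\propto\rho^{-(n+k)/2},\qquad\rho(w)=k+(w-m)^\top\Sigma^{-1}(w-m).$$
Here $g_y=N/\rho$, where $N$ is a concave quadratic with leading term $(1-k)w^\top\Sigma^{-1}w$. Since $\sqrt\rho$ is convex, $1/g_y=(\sqrt\rho)^2/N$ is convex where $N>0$. Thus the approach is valid for jointly Student values. By Theorem 1, for $k>4$ it fails once any independent unbounded value is added.

## 4 Optimal Menus

In the token model of Section 2.3, a quality below zero saves no cost, so $C(q)=C(q^+)$. The next result shows that the provider does not want to offer one.

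**Corollary 2 (Nonnegative Qualities).** Let the values be independent on $(0,\infty)$ with concave elasticities, and let each $xf_i'(x)/f_i(x)$ be strictly decreasing. If $C(q)=C(q^+)$, then the mechanism of Proposition 2 has $q\ge0$.

The first-order approach thus solves the token-pricing problem with arbitrary concave gain functions when, for example, values are independent gamma variables with shapes at least one.

With normal values and quadratic costs, the solution has an explicit representation.

**Corollary 3 (Normal Values).** Let $w\sim N(m,\Sigma)$ and $C(q)=c\cdot q+\frac12q^\top\Gamma q$, with $\Gamma$ positive definite. Let $B$ be a Brownian motion and
$$dW_t=-\Gamma\Sigma^{-1}(W_t-m)\,dt+\sqrt{2\Gamma}\,dB_t,\qquad W_0=w.$$
The optimal information rent is
$$u(w)=S(w)-\inf_\tau\mathbb E\big[\tau+S(W_\tau)\big],$$
where the infimum is over stopping times with finite mean. A type with $u(w)>0$ shares his item with no other type.

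## 5 Conclusion

Concave elasticities are the exact condition under which local incentive constraints continue to suffice as independent tasks are added. Under this condition, optimal pricing requires neither an aggregate type nor ironing.

Three questions remain open. First, for a fixed distribution with no independent unbounded coordinate, we give only a sufficient condition. Second, necessity refers to the class of all technologies, and narrower classes, such as separable costs or nonnegative qualities, may admit more distributions. Third, our results do not cover a buyer who secretly moves tokens between tasks with different technologies.

## Appendix A. Proofs

### Proof of Proposition 1

Changing the signs of $\theta$ and of its quality if needed, let $\theta$ have density $h$ and distribution function $H$ on $(-\infty,\bar\theta)$, where $\bar\theta\le\infty$. Let $J(\theta)\triangleq\theta-(1-H(\theta))/h(\theta)$, and write $\nabla u=(q,s)$.

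Each surplus function below is nondecreasing in $\theta$ and vanishes as $\theta\to-\infty$. Hence $C=\infty$ when $s<0$, and a mechanism with finite profit has $s\ge0$. By Fubini's theorem, $\mathbb Eu\ge\mathbb E[s(1-H)/h]$. Therefore
$$\Pi(u)\le\mathbb ES(w,J)-\mathbb E\Delta,\qquad\Delta\triangleq S(w,J)-w\cdot q-Js+C(q,s)\ge0,\tag{A.1}$$
with equality if $u(w,-\infty)=0$.

**Step 1: $J$ is nondecreasing and $J'$ is unbounded.** Take $S=(\theta-c)^+$ with $c<\bar\theta$. The function $\int_{-\infty}^\theta\mathbf 1\{J>c\}$ earns $\mathbb ES(w,J)$, so a convex solution has $\Delta=0$ almost everywhere. It thus has $s=1$ where $J>c$ and $s=0$ where $J<c$. Since $s$ is nondecreasing in $\theta$ and $c$ is arbitrary, $J$ is nondecreasing.

If $J'$ were bounded, then $h(\theta)\ge\text{const}/|\theta|$ near $-\infty$. This contradicts integrability.

**Step 2: The technology.** Suppose $e_y$ is not concave. Then there are a directional derivative $\partial$ and a nonnegative $\psi\in C_c^\infty(\Omega)$ with
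$$\alpha\triangleq\int e_y\,\partial^2\psi\,dw>0.$$
Fix open convex sets with $\operatorname{supp}\psi\subset U'\Subset U\Subset\Omega$. Below, $\Lambda$ denotes constants that depend only on $f,y,\psi,U,U'$.

Fix $\delta\in(0,1)$. Take a sequence of points $p$ with $G\triangleq J'(p)\to\infty$, and let $c\triangleq J(p)$. For each $p$, choose $a>0$ so that on $I\triangleq[p-2a,p+2a]$,
$$h\ge h(p)/2,\qquad|J-c|\ge G|\theta-p|/2,\qquad c+3|J-c|<\bar\theta.$$
Then choose $\varepsilon>0$ sufficiently small given $(p,a,\delta)$. In particular, in the variable $\xi\triangleq G(\theta-p)/\varepsilon$, we require that $(J-c)/\varepsilon\to\xi$ and $h/h(p)\to1$ locally uniformly, and that $\varepsilon/a\to0$. All limits are taken along this sequence, with $\delta$ fixed.

Define
$$\omega(s)=\frac{s(1-s)}2,\qquad\kappa(w)=\varepsilon\Big(1+\frac{|w-y|^2}{2\delta G^2}\Big),\qquad S(w,\theta)=\max_{0\le s\le1}\{(\theta-c)s+\kappa(w)\omega(s)\}.$$
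This is a technology. Its derivative $S_\theta$ is the projection of $\frac12+(\theta-c)/\kappa(w)$ onto $[0,1]$. Let $u$ be a convex solution of the relaxed problem.

Let $s^0(\theta)\triangleq S_\theta(y,J(\theta))$ and $u^0(\theta)\triangleq\int_{-\infty}^\theta s^0$. Since $\kappa$ is smallest at $y$, we have $C(0,s^0)=Js^0-S(y,J)$, and so $\Pi(u^0)=\mathbb ES(y,J)$. Optimality of $u$ and (A.1) give
$$\mathbb E\Delta\le\mathbb E[S(w,J)-S(y,J)]\le\mathbb E\Big[\frac{\kappa-\varepsilon}8\,\mathbf 1\{|J-c|\le\kappa/2\}\Big]\le\frac{\Lambda\varepsilon^2h(p)}{\delta G^3}.$$
For the last inequality, note that $z^{-1}\Pr(|J-c|\le z/2)$ is bounded and tends to $h(p)/G$ as $z\downarrow0$. Dominated convergence and $\mathbb E|w|^4<\infty$ yield the bound when $\delta G^2\ge1$ and $\varepsilon$ is small. Consequently,
$$\int_U\int_{\theta\in I}\frac\Delta\varepsilon\,d\xi\,dw\le\frac\Lambda{\delta G^2}.\tag{A.2}$$

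**Step 3: Rescaling.** By the definition of $C$, every point $(w',b)$ of the type space satisfies
$$\Delta\ge(w'-w)\cdot q+(b-J)s-S(w',b)+S(w,J).$$
Let $w\in U$, $\theta\in I$, and $\sigma\triangleq s-S_\theta(w,J)$. We use three choices of $(w',b)$.

- Take $w'=w$ and $b=J+\kappa\operatorname{sign}(\sigma)\min\{|\sigma|,1\}$. Since $S_\theta$ is $1/\kappa$-Lipschitz in $\theta$, we get $\Delta\ge\frac\kappa2\min\{\sigma^2,|\sigma|\}$.
- If $|J-c|>\kappa/2$, take $w'=w$ and move $b$ from $J$ by $|J-c|-\kappa/2$ in the direction of $\sigma$. Since $S_\theta$ is constant along this move, $\Delta\ge(|J-c|-\kappa/2)|\sigma|$.
- If $|\theta-p|\ge a$, take $b=J$ and move $w'$ a fixed small distance in the direction of $q$. Since $S$ does not change, $\Delta\ge|q|/\Lambda$.

On $U$, the difference $S_\theta(w,J)-s^0$ is $O(G^{-2})$, and it vanishes when $|J-c|\ge\kappa/2$. Define
$$Z(w,\xi)\triangleq\frac{G^2}\varepsilon(u-u^0),\qquad\text{so that}\qquad Z_\xi=G(s-s^0),\qquad\nabla_wZ=\frac{G^2}\varepsilon q.$$
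Combined with (A.2), the three bounds give the following.

- (i) On $U\times[-1,1]$, $Z_\xi$ is the sum of a function with $L^2$ norm at most $\Lambda/\sqrt\delta$ and a function that tends to zero in $L^1$.
- (ii) For each $\eta>0$, the $L^1$ norm of $Z_\xi$ on $\{w\in U,\ \theta\in I,\ |\xi|\ge\frac12+\eta\}$ tends to zero.
- (iii) The average of $\|\nabla_wZ\|_{L^1(U)}$ over $a\le|\theta-p|\le2a$ tends to zero.

By (iii) and Poincaré's inequality, we may subtract a constant from $Z$ so that its average over $\theta\in[p-2a,p-a]$ tends to zero in $L^1(U)$. Then (i) and (ii) eventually give $\|Z(\cdot,\xi)\|_{L^1(U)}\le\Lambda/\sqrt\delta$ for all $|\xi|\le1$. Because $Z$ is convex in $w$,
$$|Z|+|\nabla_wZ|\le\Lambda/\sqrt\delta\qquad\text{on }U'\times[-1,1].\tag{A.3}$$

Up to a constant, the convex function $(G/\varepsilon)u$ equals $(G/\varepsilon)u^0+Z/G$. It therefore converges uniformly on this set to a $C^1$ function of $\xi$. Convexity implies convergence of the gradients, so
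$$s\to\tfrac12+\xi\qquad\text{locally uniformly on }U'\times(-\tfrac12,\tfrac12).\tag{A.4}$$

Finally, define
$$\mu(\xi)\triangleq\int Z(w,\xi)\,\partial^2\psi(w)\,dw.$$
Convexity in $w$ gives $\mu\ge0$. By (i), a subsequence converges uniformly on $[-1,1]$ to a nonnegative function $\mu_\infty\in H^1$. By (ii) and (iii), $\mu_\infty=0$ for $|\xi|\ge\frac12$.

**Step 4: The first-order condition.** For $0<s<1$, the maximum of $bs-S(w',b)$ over $b\in\mathbb R$ is $cs-\kappa(w')\omega(s)$. It is attained at $b=c+\kappa(w')(s-\frac12)$. Hence
$$C(q,s)=\max_{w'\in\overline\Omega}\{w'\cdot q+cs-\kappa(w')\omega(s)\},$$
provided that $b<\bar\theta$ at the maximizer $\hat w$. That maximizer is the projection of $y+\delta G^2q/(\varepsilon\omega(s))$ onto $\overline\Omega$. Where the proviso holds, $C$ is continuously differentiable, with
$$\nabla C=\big(\hat w,\ c+\kappa(\hat w)(s-\tfrac12)\big).$$
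Along the mechanism, (A.3) gives
$$|\hat w-y|\le\frac{\delta|\nabla_wZ|}{\omega(s)}\le\frac{\Lambda\sqrt\delta}{\omega(s)}.\tag{A.5}$$

Let $v\triangleq\partial^2\psi/f$ and fix $\Phi\in C_c^\infty(-\frac12,\frac12)$. On the support of $v\Phi$, (A.4) and (A.5) show that $\kappa(\hat w)=\varepsilon(1+O(G^{-2}))$. They also show that eventually the proviso holds uniformly and $u>0$ there.

In the relaxed problem we may therefore perturb $u$ by small multiples of $v(w)\Phi(\xi)$ of either sign. After integration by parts in $\theta$, the first-order condition is
$$\mathbb E\Big[(w-\hat w)\cdot\nabla v\,\Phi+\frac G\varepsilon\Big(J-c-\kappa(\hat w)(s-\tfrac12)\Big)v\,\Phi'\Big]=0.$$
On this support $J-c=\varepsilon(s^0-\frac12)$, so the coefficient of $v\Phi'$ is $-Z_\xi+O(1/G)$. Moreover,
$$\int(w-y)\cdot\nabla v\,f\,dw=-\int(n+e_y)\,\partial^2\psi\,dw=-\alpha.$$
Divide the first-order condition by $\varepsilon h(p)/G$, apply (A.5), and pass to the limit:
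$$\Big|\alpha\int\Phi+\int\mu_\infty'\Phi'\Big|\le\Lambda\sqrt\delta\int\frac{|\Phi(\xi)|}{\omega(\frac12+\xi)}\,d\xi.$$

Now let $\Phi$ tend to $\omega(\frac12+\xi)$ in $H^1_0(-\frac12,\frac12)$, staying between zero and that function. Since $\omega''=-1$ and $\int_0^1\omega=1/12$,
$$\frac\alpha{12}+\int\mu_\infty\le\Lambda\sqrt\delta.$$
But $\alpha>0$, $\mu_\infty\ge0$, and $\Lambda$ does not depend on $\delta$. This is a contradiction for small $\delta$. $\square$

### Proof of Proposition 2

Write $D(\varphi)$ for the integral in (1). Any $u$ in the relaxed problem satisfies
$$w\cdot\nabla u-C(\nabla u)\le S(\varphi)+(w-\varphi)\cdot\nabla u,\qquad\int(w-\varphi)\cdot\nabla u\,f=\int u\,(f-\nu).$$
Since $u\ge u_0$ and $\nu\ge0$, it follows that $\Pi(u)\le D(\varphi)$. It suffices to find a convex $u$ with $u_0\le u\le S$ and $\Pi(u)\ge\inf D$.

**Step 1: A smooth problem.** Let $P=\{\ell_j>0\text{ for all }j\}\Subset\Omega$ be a polytope, with affine functions $\ell_j\le1$ on $P$. Let $L\triangleq-\sum_j\log\ell_j$. Given $\delta>0$, let $\bar S$ be a convex mollification of $S$ with $S\le\bar S\le S+\delta$ on $\overline P$. Define
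$$\hat S=\bar S+\delta L,\qquad\hat u_0=u_0+\delta L,\qquad\hat C(q)=\sup_{y\in P}\{y\cdot q-\hat S(y)\}.$$
Then $Y\triangleq\nabla\hat C=(\nabla\hat S)^{-1}$ is a diffeomorphism from $\mathbb R^n$ onto $P$, and $A\triangleq D^2\hat C$ is positive definite.

Call a $C^{1,1}_{\rm loc}$ function $u$ a *supersolution* if
$$\operatorname{div}Y(\nabla u)=\operatorname{tr}\big(A(\nabla u)D^2u\big)\le g_{Y(\nabla u)}(w)\quad\text{a.e.}\tag{A.6}$$
The function $\hat S$ is a supersolution, since for it (A.6) reads $n\le n+1$.

**Step 2: Convex envelopes.** *Let $v$ be continuous on $P$ and tend to $+\infty$ at $\partial P$. Suppose that at each point, $v$ is touched from above by a function that is a supersolution near that point. Then the convex envelope $\check v$ is a supersolution.*

Fix $w\in P$ and $q\in\partial\check v(w)$, and let $y=Y(q)$. Let $X$ equal $A(q)^{1/2}$ times a uniform point on the sphere of radius $\sqrt n$. For a function $\phi$, define
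$$\mathcal D\phi(x)\triangleq\limsup_{r\downarrow0}\,2r^{-2}\,\mathbb E[\phi(x+rX)-\phi(x)].$$
This equals $\operatorname{tr}(A(q)D^2\phi(x))$ wherever $\phi$ has a second-order expansion.

Because $v$ blows up at $\partial P$, there are points $x_j\in P$ and positive weights $\lambda_j$ summing to one such that $w=\sum\lambda_jx_j$ and $\check v(w)=\sum\lambda_jv(x_j)$. Each $x_j$ minimizes $v(x)-q\cdot x$.

Let $\phi_j$ touch $v$ from above at $x_j$. Then $\nabla\phi_j(x_j)=q$, and
$$0\le\mathcal D\phi_j(x_j)\le\gamma_j\triangleq g_y(x_j).$$
The upper bound follows from the mean value formula. Indeed, (A.6) and the boundedness of $D^2\phi_j$ give $\operatorname{tr}(A(q)D^2\phi_j)\le\gamma_j+o(1)$ near $x_j$.

For any $m_j\ge0$ with $\sum\lambda_jm_j=1$ and all small $z$, we have $\check v(w+z)\le\sum\lambda_j\phi_j(x_j+m_jz)$. Hence
$$\mathcal D\check v(w)\le\min_m\sum_j\lambda_jm_j^2\gamma_j=\Big(\sum_j\frac{\lambda_j}{\gamma_j}\Big)^{-1}\le g_y(w).\tag{A.7}$$
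The last inequality is harmonic concavity, extended to finitely many points by induction.

The function $\check v(w+z)-\check v(w)-q\cdot z$ is nonnegative and convex in $z$. Its maximum over the ellipsoid traced by $rX/2$ is thus at most a dimensional constant times its mean over the one traced by $rX$. By (A.7), the upper symmetric second derivatives of $\check v$ along lines are locally bounded above. So $\check v$ is locally semiconcave and, being convex, is $C^{1,1}_{\rm loc}$. Now (A.7) gives (A.6).

**Step 3: A minimal supersolution.** Let $\mathcal U$ be the set of convex supersolutions with $\hat u_0\le u\le\hat S$. Convexity bounds their gradients locally uniformly, and (A.6) then bounds their Hessians. The divergence form of (A.6) passes to limits. Hence $\mathcal U$ is nonempty and compact in $C^1_{\rm loc}$. Let $u$ minimize $\int_Pu$ over $\mathcal U$.

We claim that (A.6) is an equality almost everywhere on $\{u>\hat u_0\}$. Otherwise it is strict at some point $w_0$ of this set where $\nabla u$ is differentiable. Let $\phi$ be the second-order Taylor polynomial of $u$ at $w_0$, plus $\eta|w-w_0|^2-\eta r^2/4$.

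For small $\eta$ and then small $r$, the function $\phi$ is a supersolution above $\hat u_0$ on the ball of radius $r$ around $w_0$. It exceeds $u$ near the boundary of this ball, and $\phi(w_0)<u(w_0)$. Replace $u$ by $\min\{u,\phi\}$ on the ball and take the convex envelope. By Step 2 and the convexity of $\hat u_0$, the result lies in $\mathcal U$. It has a smaller integral, which is a contradiction.

Define
$$\varphi\triangleq Y(\nabla u),\qquad\nu\triangleq f+\operatorname{div}(f(w-\varphi))=f\,\big(g_{\varphi(w)}(w)-\operatorname{div}\varphi\big).$$
Since $\operatorname{div}\varphi\ge0$, we have $0\le\nu\le Mf$, where $M\triangleq\max_{w,y\in\overline P}g_y(w)$ does not depend on $\delta$. By the claim, $\nu=0$ almost everywhere on $\{u>\hat u_0\}$.

**Step 4: No flux through the boundary.** Since $\nabla u(w)=\nabla\hat S(\varphi)$ and $u$ is convex,
$$\hat S(w)-\hat S(\varphi)-\nabla\hat S(\varphi)\cdot(w-\varphi)\le(\hat S-u)(w)-(\hat S-u)(\varphi)\le\sup_P(\bar S-u_0).$$
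The left side is at least $\delta\sum_j(r_j-1-\log r_j)$, where $r_j=\ell_j(w)/\ell_j(\varphi)$. Thus each $r_j$ is bounded away from zero and infinity. It follows that $|\ell_j(w)-\ell_j(\varphi)|\le\text{const}\cdot\ell_j(w)$, that $(w-\varphi)\cdot\nabla u$ is bounded, and that $\hat S(\varphi)$ is integrable.

Let $\chi$ be a smooth function equal to zero below $1$ and to one above $2$, and let $\chi_\eta=\prod_j\chi(\ell_j/\eta)$. Then $(w-\varphi)\cdot\nabla\chi_\eta$ is bounded uniformly in $\eta$ and tends to zero pointwise. Inserting these cutoffs gives
$$\int_P(w-\varphi)\cdot\nabla v\,f=\int_Pv\,(f-\nu)$$
for $v\in C^1(\overline P)$ and for $v=u$.

The first case shows that $\varphi$, extended by the identity outside $P$, is a virtual type. The second case and Step 3 give
$$\int_P\big[w\cdot\nabla u-\hat C(\nabla u)-u\big]f=\int_P\big[\hat S(\varphi)f-\hat u_0\nu\big]\ge D(\varphi)-\int_{\Omega\setminus P}(S-u_0)f-\delta M\int_PLf.\tag{A.8}$$

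**Step 5: Passing to the limit.** Take polytopes $P_k\uparrow\Omega$. Choose $\delta_k\to0$ so fast that $\delta_kM_k\int_{P_k}L_kf\to0$ and $\delta_kL_k\to0$ locally uniformly. A subsequence of the functions $u_k$ converges locally uniformly to a convex $u$ with $u_0\le u\le S$, and the gradients converge almost everywhere.

For each $y\in\Omega$ and large $k$, we have $\hat C_k(\nabla u_k)\ge y\cdot\nabla u_k-\hat S_k(y)$. Hence $\liminf\hat C_k(\nabla u_k)\ge C(\nabla u)$. The bracket on the left of (A.8) is at most $S-u_0+\delta_k$. Fatou's lemma now gives $\Pi(u)\ge\limsup D(\varphi_k)\ge\inf D$. $\square$

### Proof of Theorem 1

The elasticity of a product density is the sum of the elasticities of its factors. So statement 1 implies statement 2, by Proposition 2. Statement 2 implies statement 3, because the normal density has concave elasticities. Statement 3 implies statement 1, by Proposition 1. $\square$

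### Proof of Corollary 1

Sufficiency is Proposition 2. For necessity, apply Proposition 1 twice, with $\theta=w_1$ and with $\theta=w_2$.

On $(0,\infty)$, the function $(x-y)f_i'/f_i$ is concave for all $y>0$ if and only if $xf_i'/f_i$ and $-f_i'/f_i$ are concave. To see this, let $y\to0$ and $y\to\infty$. On $\mathbb R$, letting $y\to\pm\infty$ shows that $f_i'/f_i$ is affine, so $f_i$ is normal.

For the smoothness claim, let $S$ be a technology from the proof of Proposition 1 for which the approach fails, and let $V$ be its relaxed value. Let $S_k\ge S$ be a mollification of $S$ at scale $1/k$, plus $|w|^2/k$. The costs $C_k\le C$ are smooth and strictly convex, and the $S_k$ have a common quadratic bound.

Suppose each of the corresponding relaxed problems had a convex solution $u_k$. Its profit would be at least $V$, so $\mathbb Eu_k$ would be bounded. A subsequence would then converge locally uniformly. As in Step 5 above, the limit would be a convex $u\ge0$ with $\Pi(u)\ge V$, a contradiction. $\square$

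### Proof of Corollary 2

Write $w=(x,w')$, where $x=w_i$. Let $\tilde u(\cdot,w')$ be the isotonic regression of $u(\cdot,w')$ under $f_i$:
$$\tilde u(x,w')=\inf_{b>x}\,\sup_{a<x}\,\mathbb E\big[u(w_i,w')\mid a<w_i<b\big].$$
Since $u$ is convex, $\tilde u(\cdot,w')$ equals the average of $u(\cdot,w')$ on an initial interval and equals $u$ beyond it. The interval may be empty or the whole half-line. The difference $\tilde u-u$ is bounded in $x$, has mean zero, and changes sign at most once, from negative to positive.

The conditional averages are convex in $w'$ and locally uniformly bounded, because $0\le u\le S$ and $S$ is nondecreasing and integrable. So $\tilde u$ is locally Lipschitz. On the initial interval, its $x$-derivative is zero and its $w'$-gradient is the average of that of $u$.

By Jensen's inequality and $C(q)=C(q^+)$, replacing $u$ by $\tilde u$ does not raise expected cost. By independence, it does not change $\mathbb E[w'\cdot\nabla_{w'}u-u]$.

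The function $xf_i(x)$ is unimodal and $f_i$ is integrable, so $xf_i(x)$ vanishes at $0$ and at $\infty$. For each $w'$, the remaining term of profit therefore changes by
$$\int x\,\partial_x(\tilde u-u)f_i\,dx=-\int(\tilde u-u)\,\frac{xf_i'}{f_i}\,f_i\,dx.$$
By the single sign change and the strictly decreasing elasticity, this is positive unless $\tilde u=u$. Optimality thus makes $u$ nondecreasing in every coordinate. $\square$

### Proof of Corollary 3

The optimum $u$ is unique because $C$ is strictly convex. Let $R\triangleq S-u$, so that $0\le R\le S$. The generator of $W$ is $\mathcal Lv=f^{-1}\operatorname{div}(f\,\Gamma\nabla v)$.

We have $w-\nabla C(\nabla u)=\Gamma\nabla R$. Since $u$ solves the relaxed problem, its first-order condition is $\mathcal LR\ge-1$, with equality on $\{u>0\}$. Together with convexity, this makes $u$ locally $C^{1,1}$, with polynomially bounded derivatives.

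Itô's formula in Krylov's form now gives $R(w)\le\mathbb E[\tau+S(W_\tau)]$ for every stopping time with finite mean. Equality holds at the first hitting time $\tau^*$ of $\{u=0\}$. To justify both statements, stop at $\tau\wedge T$ and let $T\to\infty$, using the uniformly bounded moments of $W_T$ and the bound $\mathbb E[\tau^*\wedge T]\le R(w)$. This proves the formula.

Suppose $u(w)>0$, so that $\tau^*>0$. The process started at $w+z$ is $W_t+E_tz$, where $E_t=\exp(-t\Gamma\Sigma^{-1})$. Hence
$$u(w+z)\ge S(w+z)-\mathbb E\big[\tau^*+S(W_{\tau^*}+E_{\tau^*}z)\big],$$
with equality at $z=0$. The right side is quadratic in $z$, with Hessian
$$\Gamma^{-1}-\mathbb E\big[E_{\tau^*}^\top\Gamma^{-1}E_{\tau^*}\big]=2\,\mathbb E\int_0^{\tau^*}E_t^\top\Sigma^{-1}E_t\,dt.$$
This matrix is positive definite. So $u$ lies strictly above its tangent plane away from $w$, and no other type chooses the item of type $w$. $\square$
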